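# Sets without squares, and an inverse theorem for the three-direction Gowers norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $[n]^2$ with no axis-parallel square has density $O((\log\log\log n)^{-c})$. The same holds for every four-point pattern in $\mathbb Z^2$ with no three points collinear. The main ingredient is an inverse theorem for the Gowers norm in the directions $(1,0),(0,1),(1,-1)$. Over $\mathbb F_p^n$ we obtain a global inverse theorem, which proves Milićević's inverse conjecture for this norm in every characteristic.

## 1. Introduction

### 1.1 Previous work

Furstenberg and Katznelson [4] proved that dense subsets of large grids contain a homothetic copy of any given finite pattern. Gowers [5] asked for *reasonable* bounds in this theorem, meaning a saving of at least a fixed iterate of the logarithm. The hypergraph regularity proofs [6, 12] do not give this.

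For corners $(x,y),(x+d,y),(x,y+d)$, reasonable bounds are due to Shkredov [17], and quasipolynomial bounds to Jaber, Liu, Lovett, Ostuni and Sawhney [8]. Peluse [13] obtained a reasonable bound in $\mathbb F_p^n\times\mathbb F_p^n$ for the L-shape, a four-point pattern with three collinear points. For squares
$$(x,y),\quad(x+d,y),\quad(x,y+d),\quad(x+d,y+d),$$
the known density bounds are of regularity type; see Solymosi [18], who used the work of Frankl and Rödl [3]. To my knowledge, no reasonable density bound was known over the integers for any genuinely two-dimensional four-point pattern.

The obstacle is the following directional norm of a function $f$ on $G\times G$, where $G$ is a finite abelian group and $\Delta_hf(z)=f(z+h)\overline{f(z)}$:
$$\|f\|_\bullet^8=\mathbb E_{z\in G^2}\,\mathbb E_{h_1,h_2,h_3\in G}\ \Delta_{(h_1,0)}\Delta_{(0,h_2)}\Delta_{(h_3,-h_3)}f(z).$$
Austin [1] studied the extremal and near-extremal functions for directional norms. Milićević [11] formulated an inverse conjecture for them over finite fields, and proved it for a family of norms that does not include $\|\cdot\|_\bullet$. An inverse theorem for this norm is Problem 4.5 in Peluse's survey [14]. See also the discussion of Problem 52 in Kuca's recent survey [10].

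### 1.2 Results

**Theorem 1.** Let $p_0,p_1,p_2,p_3\in\mathbb Z^2$, with no three collinear. There is $c>0$ such that, for large $n$, every $E\subseteq[n]^2$ containing no configuration $\{z+dp_i:0\le i\le3\}$ with $z\in\mathbb Z^2$ and $d\in\mathbb Z\setminus\{0\}$ satisfies
$$|E|\ll \frac{n^2}{(\log\log\log n)^{c}}.$$

Call a function *bounded* if its modulus is at most $1$. Write $e(\theta)=e^{2\pi i\theta}$ and $e_p(t)=e(t/p)$. Throughout, $0<\delta\le1/2$, and $C$ is a sufficiently large constant that may change between statements. Constants are absolute, except that in Theorem 1 and §5 they may depend on the pattern.

**Theorem 2.** Let $p$ be any prime and $G=\mathbb F_p^n$. If $f:G^2\to\mathbb C$ is bounded and $\|f\|_\bullet\ge\delta$, then there are a bilinear form $B$ and bounded functions $a,b,c$ on $G$ such that
$$\big|\mathbb E_{u,v}f(u,v)\,a(u)b(v)c(u+v)\,e_p(B(u,v))\big|\ge p^{-\exp(\delta^{-C})}.$$

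Conversely, the left side is at most $\|f\|_\bullet$, by the Gowers–Cauchy–Schwarz inequality. We do not treat norms with more than three directions, or three-dimensional corners.

The version needed for Theorem 1 requires some notation. For $x\in G^k$ and $t\in G$, put $x+t=(x_1+t,\dots,x_k+t)$ and $g^t(x)=g(x+t)$.

- A function $g$ is *invariant* if $g^t=g$ for all $t$.
- It is *$(q,\vartheta)$-stable* if $g^q=g$ outside a set of density at most $\vartheta$. Then $g^{jq}=g$ outside a set of density at most $|j|\vartheta$.
- A *cylinder product* on $G^3$ is a product $a_1a_2a_3$ in which $a_i$ is bounded and independent of $x_i$. These indices are read modulo $3$.

For $x,y\in G^3$ and $I\subseteq[3]$, let $(x,y)_I$ have $i$th coordinate $x_i$ if $i\in I$, and $y_i$ otherwise. With $\mathcal C$ denoting conjugation, the box norm is given by
$$\|F\|_\square^8=\mathbb E_{x,y}\prod_{I\subseteq[3]}\mathcal C^{|I|}F((x,y)_I).$$
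The invariant functions on $G^3$ are those of the form $F(x)=f(x_2-x_1,x_3-x_2)$, and then $\|F\|_\square=\|f\|_\bullet$. A cylinder product $a$ with unimodular factors satisfies
$$a(x)=\prod_{I\ne[3]}\mathcal C^{|I|}a((x,y)_I).\tag{1}$$

**Theorem 3.** Put $\rho=\exp(-\delta^{-C})$, and let $N\ge\exp(\rho^{-2})$ be prime. Let $F$ be bounded and invariant on $\mathbb Z_N^3$, with $\|F\|_\square\ge\delta$. Then there are an integer $1\le q\le\sqrt N$ and a cylinder product $a$ with $(q,N^{-\rho})$-stable factors such that $|\mathbb E\,Fa|\ge\delta^C$.

### 1.3 Method

A function with large box norm trivially correlates with a cylinder product. The difficulty is to make the factors respect translations. We attach a trilinear form to each $x\in G^3$ and show that, on a large product set, these forms are nearly isomorphic. A rigidity property of maximisers of *complex* trilinear forms (Lemma 4) then lets us choose near-maximisers that are translation-equivariant up to phases. This is the main new idea. The phases define an approximate $2$-cocycle. It is bilinear on a vector space and trivial on a progression, up to coboundaries and small errors.

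Several other ideas are borrowed. Austin [1] identified the role of cohomology. Correcting an approximate cocycle by averaging goes back at least to Kazhdan [9]. We replace functions by dual functions as in [15]. Section 4 uses the weighted Cauchy–Schwarz method of Green and Tao [7] and the densification idea of Conlon, Fox and Zhao [2]. Section 5 follows the scheme of Shkredov [17] and Peluse [13]. The only deep external input is Gowers's local inverse theorem, stated in §5.

All $L^r$ norms use uniform probability measure. Inner products are linear in the first argument, and the phase of $0$ is taken to be $1$.

## 2. The structural argument

### 2.1 Two lemmas on trilinear forms

For a trilinear form $T$ on finite-dimensional complex Hilbert spaces, let $\|T\|$ be the maximum of $|T|$ on triples of unit vectors.

**Lemma 4 (rigidity).** Suppose $\|T\|=1=T(v_1,v_2,v_3)$, where the $v_i$ are unit vectors. Then for every $z$,
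$$\|T(z,\cdot,v_3)\|^2+\|T(z,v_2,\cdot)\|^2\le\|z\|^2+|\langle z,v_1\rangle|^2.$$

*Proof.* The functional $T(\cdot,v_2,v_3)$ has norm $1$ and equals $1$ at $v_1$, so it is $\langle\cdot,v_1\rangle$. The same holds in the other slots. Hence for $h_i\perp v_i$ and $s\in\mathbb C$,
$$T(v_1+sh_1,v_2+sh_2,v_3+sh_3)=1+s^2Q+O(|s|^3),$$
where $Q=T(h_1,h_2,v_3)+T(h_1,v_2,h_3)+T(v_1,h_2,h_3)$. Let $s\to0$ with $s^2Q\ge0$. Since $\|T\|=1$, we get $|Q|\le\frac12\sum\|h_i\|^2$. Apply this also with $-h_1$ in place of $h_1$, and subtract:
$$|T(h_1,h_2,v_3)+T(h_1,v_2,h_3)|\le\tfrac12\textstyle\sum_i\|h_i\|^2.$$

The functionals $T(h_1,\cdot,v_3)$ and $T(h_1,v_2,\cdot)$ vanish at $v_2$ and $v_3$ respectively. Let their norms be $A$ and $B$. Taking $h_2,h_3$ to be the vectors representing them gives $A^2+B^2\le\|h_1\|^2$.

Finally write $z=cv_1+h_1$. The left side of the lemma is $2|c|^2+A^2+B^2\le\|z\|^2+|c|^2$. ∎

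We identify a function $R$ on $G^3$ with the form
$$R(\xi_1,\xi_2,\xi_3)=\mathbb E_yR(y)\xi_1(y_1)\xi_2(y_2)\xi_3(y_3)$$
on $L^2(G)$. Note that $\|R\|\le\|R\|_2$.

**Lemma 5.** Let $R$ be a bounded function on $G^3$ and let $0<\tau\le1/2$.

(a) There is $R'$ with $\|R-R'\|\le3\tau$ that is a linear combination of at most $\tau^{-6}$ products $u_1(y_1)u_2(y_2)u_3(y_3)$ of bounded functions, with coefficients of modulus at most $\tau^{-3}$.

(b) The set of functionals $R(\cdot,\xi_2,\xi_3)$ with $\|\xi_2\|_2,\|\xi_3\|_2\le1$ can be split into $\exp(\tau^{-O(1)})$ parts of diameter $O(\tau)$. The same holds in the other slots.

*Proof.* Define $A:L^2(G^2)\to L^2(G)$ by $Ag(y_1)=\mathbb E_{y_2,y_3}R(y)g(y_2,y_3)$. Its Hilbert–Schmidt norm is at most $1$, and $\|Ag\|_\infty\le\|g\|_2$. So at most $\tau^{-2}$ singular values exceed $\tau$, and the corresponding unit singular vectors in $L^2(G)$ have sup norm at most $\tau^{-1}$. If $\Pi_1$ projects onto their span, then $\|(1-\Pi_1)A\|\le\tau$.

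A $\tau$-net in the unit ball of this span gives (b). For (a), define $\Pi_2,\Pi_3$ similarly and take $R'=(\Pi_1\otimes\Pi_2\otimes\Pi_3)R$. ∎

### 2.2 A family of nearly isomorphic forms

For the rest of §2, let $F$ be bounded and invariant on $G^3$, with $\|F\|_\square\ge\delta$. Let $0<\eta\le1/2$, assume $|G|\ge(\delta\eta)^{-C}$, and put $\kappa=\delta^{64}$.

Start with $F_I=\mathcal C^{|I|}F$, so that $\mathbb E\prod_IF_I((x,y)_I)\ge\delta^8$. For a given $I$, this average equals $\mathbb E\,F_ID$, where $D$ is the average of the other seven factors over the other three variables. The function $D$ is bounded and invariant, and it is an average of cylinder products. Replacing $F_I$ by $\overline D$ changes the average to $\|D\|_2^2$, which is at least the square of its old value.

Do this successively for $I=\{1\},\{2\},\{3\}$. The average is then at least $\kappa$. Define
$$T_x(y)=F(y)\,F_{\{1\}}(x_1,y_2,y_3)\,F_{\{2\}}(y_1,x_2,y_3)\,F_{\{3\}}(y_1,y_2,x_3).$$
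For fixed $x$, each of the four remaining factors depends on at most one $y_i$. Therefore $\mathbb E_x\|T_x\|\ge\kappa$. By invariance,
$$T_{x+t}(\xi_1,\xi_2,\xi_3)=T_x(\xi_1^t,\xi_2^t,\xi_3^t).\tag{2}$$

Put $\tau=\kappa\eta^2$ and $\varepsilon=\tau^2$.

**Lemma 6.** There exist

- a set $U=U_1\times U_2\times U_3\subseteq G^3$ of density at least $\exp(-\varepsilon^{-O(1)})$,
- an integer $d$ and a form $T^0$ on $(\mathbb C^d)^3$ with norm $\lambda\ge\kappa/2$, and
- isometries $J_i(x):\mathbb C^d\to L^2(G)$, with $J_i(x)$ independent of $x_i$,

such that
$$\operatorname{err}(x):=\big\|T_x-T^0\big(J_1(x)^*\,\cdot\,,J_2(x)^*\,\cdot\,,J_3(x)^*\,\cdot\,\big)\big\|$$
has mean at most $\varepsilon$ on $U$.

*Proof.* We make three approximations, each with mean error at most $\varepsilon^2/12$ in the norm of forms.

Call $\theta_i(x,y_i)$ *split* if it is a product of a bounded function of $(x_{i+1},y_i)$ and a bounded function of $(x_{i+2},y_i)$. Each $F_{\{i\}}$ is an average of cylinder products. So $T_x(y)$ is an average of functions $R(y)\prod_i\theta_i(x,y_i)$, with $R$ bounded and the $\theta_i$ split.

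First, random sampling approximates this average in $L^2(G^6)$ by an average of $\varepsilon^{-O(1)}$ such functions. Second, apply Lemma 5(a) to each sampled $R$, noting that multiplication by the $\theta_i$ does not increase the norm of a form. We obtain the approximation
$$T'_x(\xi_1,\xi_2,\xi_3)=\sum_{j=1}^dc_j\prod_{i=1}^3(A_i(x)\xi_i)_j,\qquad (A_i(x)\xi)_j=\mathbb E_{u\in G}\theta_{ij}(x,u)\xi(u),$$
where $d,|c_j|\le\varepsilon^{-O(1)}$ and each $\theta_{ij}$ is split.

Let $\Gamma_i=A_iA_i^*$, so $\|\Gamma_i\|\le d$. Since $d\le|G|$, polar decomposition gives $A_i=\Gamma_i^{1/2}J_i^*$, with $J_i(x)$ an isometry independent of $x_i$.

Third, we make the $\Gamma_i$ constant on cells. Each entry of $\Gamma_i(x)$ has the form $\mathbb E_uP(x_{i+1},u)P'(x_{i+2},u)$ with $P,P'$ bounded. Sample $m$ values of $u$, and partition $G$ according to the values of all the $P(\cdot,u)$ and $P'(\cdot,u)$ at the sampled points, to accuracy $1/m$. This gives $m^{O(d^2m)}$ product cells in $G^3$.

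For a suitable sample, each $\Gamma_i$ is within $O(dm^{-1/2})$ of a function constant on cells, in root mean square Hilbert–Schmidt norm. It is therefore equally close to its cell average $\widetilde\Gamma_i$, which is positive semidefinite. Positive semidefinite matrices satisfy $\|\Gamma^{1/2}-\widetilde\Gamma^{1/2}\|\le\|\Gamma-\widetilde\Gamma\|^{1/2}$ in operator norm. So for a suitable $m=\varepsilon^{-O(1)}$ we may replace each $\Gamma_i$ by $\widetilde\Gamma_i$.

On each cell put $T^0(z_1,z_2,z_3)=\sum_jc_j\prod_i(\widetilde\Gamma_i^{1/2}z_i)_j$. Then $\mathbb E_x\operatorname{err}(x)\le\varepsilon^2/4$.

Discard the cells with mean error greater than $\varepsilon$, and those of density less than $\varepsilon/4$ divided by the number of cells. This removes density at most $\varepsilon/2$. On some remaining cell $U$, the mean of $\|T_x\|$ is at least $\kappa-\varepsilon/2$. There $\lambda\ge\kappa-3\varepsilon/2\ge\kappa/2$. ∎

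### 2.3 Equivariant near-maximisers

**Proposition 7.** There are unit vectors $\alpha_i(x)\in L^2(G)$, independent of $x_i$ and satisfying $\alpha_i(x+t)^t=\alpha_i(x)$, with the following property. The invariant function
$$\phi(x)=\lambda^{-1}T_x(\alpha_1(x),\alpha_2(x),\alpha_3(x))$$
satisfies $\mathbb E_{x\in V}|\phi(x)-a(x)|=O(\eta)$ for some unimodular cylinder product $a$ and some $V=V_1\times V_2\times V_3$ of density at least $\exp(-(\delta\eta)^{-O(1)})$.

*Proof.* Choose unit vectors $v_i$ with $T^0(v_1,v_2,v_3)=\lambda$, and put $\xi_i(x)=J_i(x)v_i$. Call $x\in U$ *good* if $\operatorname{err}(x)\le\tau$. All but a proportion $\tau$ of $U$ is good.

**Step 1: types.** For $x\in U$ put $x^0=x-x_1$. Fix the partitions of Lemma 5(b) for each form $T_{x^0}$. The *type* of $x$ records $x^0$, the part containing the functional
$$T_{x^0}\big(\cdot,\xi_2(x)^{x_1},\xi_3(x)^{x_1}\big),$$
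and the corresponding parts for the other two slots. There are at most $L|G|^2$ types, where $L=\exp(\tau^{-O(1)})$.

If $x$ is good, the displayed functional is within $\tau$ of $\lambda\langle\cdot,\xi_1(x)^{x_1}\rangle$. Thus, if $x$ and $x+t$ are good and have the same type,
$$\|\xi_i(x+t)^t-\xi_i(x)\|_2=O(\tau/\kappa)=O(\eta^2)\qquad(i=1,2,3).\tag{3}$$

**Step 2: the set $V$.** Choose $X^1,X^2,X^3$ independently and uniformly from $U$. Each of the $27$ triples $(X_1^j,X_2^k,X_3^l)$ is uniform on $U$, so all of them are good with probability at least $1-27\tau$. Type classes with fewer than $|U|/(10L|G|^2)$ elements cover at most a tenth of $U$.

By Markov's inequality, we can therefore fix the types of $X^1,X^2,X^3$ so that each of the three classes has at least $|U|/(10L|G|^2)$ elements, and all $27$ triples are good with conditional probability $1-O(\tau)$.

A type class consists of translates of one triple. So $X^i$ is now determined by $x_i:=X_i^i$, and $x=(x_1,x_2,x_3)$ is uniform on a product set $V$ of the required density. Call $x\in V$ *very good* if its $27$ triples are good. These include $x$ itself and each $X^i$.

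**Step 3: rigidity.** We claim that if $x,x'$ are very good and $x'_j=x_j+t$ for both $j\ne i$, then
$$|\langle\xi_i(x')^t,\xi_i(x)\rangle|\ge1-O(\eta^2).\tag{4}$$

Take $i=1$, and put $z=J_1(x)^*\xi_1(x')^t$. The second and third triples belonging to $x'$ are $X^2+t$ and $X^3+t$. Consider $Y=(X^2_1,x_2,x_3)$. Both $Y$ and $Y+t$ are good. Put $\zeta_j=\xi_j(Y+t)^t$. By (2), we have $T_Y(\zeta_1,\zeta_2,\zeta_3)=\lambda+O(\tau)$, and hence
$$T^0\big(J_1(Y)^*\zeta_1,J_2(Y)^*\zeta_2,J_3(Y)^*\zeta_3\big)=\lambda+O(\tau).$$

The first argument is $z$, since $Y$ and $x$ agree in their last two coordinates. The triples $Y$ and $X^2$ agree in their first two coordinates. So (3), applied to $X^2$, shows that the third argument is within $O(\eta^2)$ of $v_3$. Consequently
$$\|T^0(z,\cdot,v_3)\|\ge\lambda(1-O(\eta^2)).$$
The same argument with $Y=(X_1^3,x_2,x_3)$ gives this bound for $\|T^0(z,v_2,\cdot)\|$. Since $\|z\|\le1$, Lemma 4 applied to $T^0/\lambda$ gives $|\langle z,v_1\rangle|\ge1-O(\eta^2)$. This is (4).

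**Step 4: the vectors $\alpha_i$.** The group $G$ acts freely on the pairs $(x_{i+1},x_{i+2})$. In each orbit choose one pair, belonging to a very good triple whenever possible. Put $\alpha_i=\xi_i$ at that pair, and extend by $\alpha_i(x+t)^t=\alpha_i(x)$.

Let $a_i(x)$ be the phase of $\langle\alpha_i(x),\xi_i(x)\rangle$. For very good $x$, (4) gives $\|\alpha_i(x)-a_i(x)\xi_i(x)\|_2=O(\eta)$. Comparing $T_x$ with $T^0$ then gives $\phi(x)=a_1(x)a_2(x)a_3(x)+O(\eta)$. Since $|\phi|\le2/\kappa$, the other $x\in V$ contribute $O(\tau/\kappa)$ to the mean error. ∎

### 2.4 Passing to a Bohr set

**Lemma 8.** There are $K=\exp((\delta\eta)^{-O(1)})$ and a set $\Xi$ of at most $K$ characters of $G$ with the following property. For every nonempty
$$P\subseteq\{h:|\gamma(h)-1|\le1/K\text{ for all }\gamma\in\Xi\},$$
there are $z\in G^3$ and a unimodular cylinder product $b$ with $\mathbb E_{x\in z+P^3}|\phi(x)-b(x)|=O(\eta)$.

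*Proof.* Let $\psi$ be the phase of $\phi$, so $|\psi-a|\le2|\phi-a|$. Put
$$D(x,y)=\Big|\phi(x)-\prod_{I\ne[3]}\mathcal C^{|I|}\psi((x,y)_I)\Big|.$$
This function on $G^6$ is invariant and at most $3/\kappa$. By (1), its mean on $V\times V$ is $O(\eta)$.

Let $\mu_1,\dots,\mu_6$ be the indicators of the six factors of $V\times V$, normalised to have mean $1$. They are at most some $L=\exp((\delta\eta)^{-O(1)})$. By invariance, the mean of $D$ on $(V\times V)+h$, for $h\in G^6$, is $\mathbb E\,D\omega_h$, where
$$\omega_h(w)=\mathbb E_t\prod_{j=1}^6\mu_j(w_j-h_j+t).$$

Let $\Xi$ consist of the characters at which some $|\widehat\mu_j|$ is at least $\beta$. By Parseval, $|\Xi|\le K:=6L\beta^{-2}$. If $h_j\in P$, then $g=\mu_j(\cdot-h_j)-\mu_j$ satisfies $\|\widehat g\|_\infty\le2\beta$.

Write $r_g(t)=\mathbb E_ug(u)g(u+t)$. Changing the $j$th coordinate of $h$ from $0$ to $h_j$ changes $\omega_h$ by a function with squared $L^2$ norm
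$$\mathbb E_t\,r_g(t)\prod_{k\ne j}r_{\mu_k}(t)\le L^5\|r_g\|_2\le L^5\|\widehat g\|_\infty\|g\|_2\le4L^6\beta.$$
Take $\beta=(\kappa\eta)^2L^{-6}$. Then $D$ has mean $O(\eta)$ on $(V\times V)+h$ for every $h\in P^6$. Averaging over $h$, we find $z,y$ with $\mathbb E_{x\in z+P^3}D(x,y)=O(\eta)$. For fixed $y$, the product in the definition of $D$ is a unimodular cylinder product in $x$. ∎

## 3. Proofs of Theorems 2 and 3

Fix a sufficiently small absolute constant $\eta$. The constants in $O(\eta)$ will not depend on $\eta$. If $|G|\le\delta^{-O(1)}$, Theorem 2 follows by taking $a,b$ to be indicators of points. So in both theorems we may apply §2. We treat the two cases together.

**Case (F): $G=\mathbb F_p^n$.** Let $P=H$ be the annihilator of $\Xi$, which has codimension at most $K$. Put $Z=\mathcal S=H$.

**Case (Z): $G=\mathbb Z_N$.** Dirichlet's theorem gives $1\le q\le\sqrt N$ with $|\gamma(q)-1|\ll N^{-1/(2K)}$ for all $\gamma\in\Xi$. Put $M=\lfloor N^{1/(4K)}\rfloor$. Then Lemma 8 applies to $P=\{0,q,\dots,(M-1)q\}$. Identify $P$ with $Z=\mathbb Z_M$ by $jq\leftrightarrow j$. Put $R=\lfloor\eta M\rfloor$ and $\mathcal S=[4R]$.

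In both cases identify the box $z+P^3$ of Lemma 8 with $Z^3$, with coordinates $h$. For functions on powers of $Z$, write $g\approx g'$ if $\|g-g'\|_1=O(\eta)$. For each $t\in\mathcal S$, we have $\phi^t=\phi$ outside a set of density $O(\eta)$, the exceptions coming from wraparound in $\mathbb Z_M$. Since $\phi\approx b$, it follows that $b^t\approx b$ for **every** $t\in\mathcal S$.

### Step 1: an approximate cocycle

Suppose a unimodular cylinder product satisfies $u_1u_2u_3\approx1$. Then there are unimodular functions $g_i(h_i)$ with $u_i\approx g_{i+1}\overline{g_{i+2}}$. Indeed, choose $o_2,o_3\in Z$ at random and put
$$g_1(h_1)=u_3(h_1,o_2),\qquad g_3(h_3)=\overline{u_1(o_2,h_3)},\qquad g_2(h_2)=u_1(h_2,o_3)g_3(o_3).$$
The hypothesis, used at $(h_1,o_2,h_3)$, $(h_1,o_2,o_3)$, $(h_1,h_2,o_3)$ and $h$, shows that the expected errors are $O(\eta)$.

Apply this to $u_i=b_i^t\overline{b_i}$. For each $t\in\mathcal S$ we get unimodular $g_{i,t}(h_i)$ with
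$$b_i^t\approx b_i\,g_{i+1,t}\,\overline{g_{i+2,t}}.\tag{5}$$

Let $s,t,s+t\in\mathcal S$. Since $b_i^{s+t}=(b_i^s)^t$, the three functions $g_{i,s+t}\overline{g_{i,s}^tg_{i,t}}$ are approximately equal on $Z^3$. They depend on different coordinates, so they are close to a common unimodular constant. That is,
$$g_{i,s+t}\approx e(\theta(s,t))\,g_{i,s}^t\,g_{i,t}\tag{6}$$
for some $\theta(s,t)\in\mathbb R/\mathbb Z$ independent of $i$. Expanding $g_{i,r+s+t}$ in two ways shows that
$$\partial\theta(r,s,t):=\theta(s,t)-\theta(r+s,t)+\theta(r,s+t)-\theta(r,s)$$
has a real representative $\omega(r,s,t)=O(\eta)$ wherever it is defined.

### Step 2: removing the cocycle

The expression
$$\omega(s,t,u)-\omega(r+s,t,u)+\omega(r,s+t,u)-\omega(r,s,t+u)+\omega(r,s,t)$$
is an integer of size $O(\eta)$, so it vanishes. Replace $\theta(s,t)$ by $\theta(s,t)+\mathbb E_u\omega(s,t,u)$. Here $u$ ranges over $H$ in case (F). In case (Z) it ranges over $[R]$, and we restrict to $s+t\le3R$. Then (6) still holds, and the new $\theta$ satisfies
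$$\partial\theta(r,s,t)=\mathbb E_u\big(\omega(r,s,t+u)-\omega(r,s,u)\big).\tag{7}$$

We may also multiply $g_{i,t}$ by $e(-\beta(t))$ for any function $\beta$. This preserves (5) and (7), and subtracts the coboundary $\beta(s+t)-\beta(s)-\beta(t)$ from $\theta$.

**In case (Z),** take $\beta(1)=0$ and $\beta(s+1)=\beta(s)+\theta(s,1)$. This makes $\theta(s,1)=0$. By (7),
$$\theta(s,t+1)-\theta(s,t)=\partial\theta(s,t,1)=O(\eta/R).$$
So $\theta(s,t)=O(\eta)$ modulo $1$ for $s,t\in[R]$. Put $\chi=1$.

**In case (F),** (7) says that $\theta$ is an exact cocycle. We use the standard fact that it then differs by a coboundary from $B/p$, for some bilinear form $B$. To recall the proof, $\theta(s,t)-\theta(t,s)$ is alternating and biadditive, so it equals $(B(s,t)-B(t,s))/p$ for a triangular $B$. The symmetric cocycle $\theta-B/p$ defines an abelian extension of $H$ by the divisible group $\mathbb R/\mathbb Z$, and such an extension splits.

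We may thus assume $\theta=B/p$. Multiply $g_{i,t}(h_i)$ by $e_p(B(t,h_i))$, and multiply $b_i$ by $e_p(B(h_{i+2},h_{i+1}-h_{i+2}))$. This preserves (5) and removes the constant from (6). It multiplies $b$ by
$$\chi=e_p\big(-B(u,v)-B(u,u)-B(v,v)\big),\qquad u=h_2-h_1,\quad v=h_3-h_2.$$
Extend $B$ to $G$ and put $h=x-z$. Then $\chi$ is an invariant unimodular cylinder product on all of $G^3$.

In both cases we now have $\chi\phi\approx b$, together with (5) and
$$g_{i,s+t}\approx g_{i,s}^t\,g_{i,t}\tag{8}$$
for all $s,t$ in $H$ or $[R]$ respectively.

### Step 3: making the factors stable

In case (F), put $\mathcal S'=H$ and $j(h)=j'(h)=-h$ for $h\in Z$. In case (Z), put $R'=\lfloor\eta R\rfloor$ and $\mathcal S'=[R']$, and for $0\le h<M$ put
$$j(h)=R-(h\bmod R),\qquad j'(h)=R'-(h\bmod R').$$
For each $t\in\mathcal S'$, we have $j(h+t)=j(h)-t$ for all but a proportion $O(\eta)$ of $h$. The distribution of $j'$ is at most twice the uniform distribution on $\mathcal S'$.

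For random $o\in Z$, define $k_i(h)=\overline{g_{i,j(h-o)}(h)}$ on $Z$. For uniform $h$, the variables $h$ and $h-o$ are independent. So (8), with $s=j(h-o)-t$, gives
$$\mathbb E_o\|g_{i,t}-k_i^t\overline{k_i}\|_1=O(\eta)\qquad(t\in\mathcal S').$$
Put $b_i'=b_i\,\overline{k_{i+1}(h_{i+1})}\,k_{i+2}(h_{i+2})$. Then $b'_1b'_2b'_3=b$. By (5), we can fix $o$ so that $\mathbb E_{t\in\mathcal S'}\|(b_i')^t-b_i'\|_1=O(\eta)$ for each $i$.

By averaging again, there is $o'\in Z$ for which the functions
$$c_i(h)=b_i'\big(h+j'(h_{i+1}-o')\big)\qquad(h\in Z^3)$$
satisfy $c_i\approx b'_i$. Each $c_i$ is independent of $h_i$. It is invariant under $H$ in case (F), and $(1,O(1/R'))$-stable in case (Z). With $c=c_1c_2c_3$ and $\eta$ small,
$$|\mathbb E_{x\in z+P^3}\,\chi\phi\overline c|\ge1/2.\tag{9}$$

### Step 4: returning to $F$

Set $\alpha_i(x)$ to zero wherever its modulus exceeds $12/\lambda$. This changes it by at most $\lambda/12$ in $L^1$. Since $T_x$ is a bounded function, $\phi$ changes by at most $1/4$.

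Now expand $\phi$ in (9), rescale the truncated $\alpha_i$, and apply (1) to $\chi$. We obtain bounded invariant functions $F'_I$ such that
$$\Big|\mathbb E_{x\in z+P^3}\,\mathbb E_{y\in G^3}\,(F\chi)(y)\,\overline{c(x)}\prod_{I\ne\emptyset,[3]}F'_I((x,y)_I)\Big|\gg\lambda^4.$$

Define $\pi:G\to Z$ to be a linear projection in case (F). In case (Z), put $\pi(mq)=m\bmod M$ for $0\le m<N$. Parametrise $x\in z+P^3$ by
$$h_i=\pi(y_{i+1})+s_i,\qquad s\in Z^3,$$
and fix $s$ by averaging. Now $x_i$ is a function of $y_{i+1}$ alone.

Every $I\ne\emptyset,[3]$ contains some $i$ with $i-1\notin I$, and the factor $F'_I((x,y)_I)$ is then independent of $y_i$. Also $c_i(x)$ is independent of $y_{i+1}$. Grouping the factors gives a cylinder product $A_1A_2A_3$ in $y$ with
$$|\mathbb E\,F\chi A_1A_2A_3|\ge\delta^{O(1)}.\tag{10}$$

**In case (Z),** replacing $y$ by $y+q$ replaces $h$ by $h+1$ and $x$ by $x+q$, except for a proportion $O(1/M)$ of $y$. The distribution of $h$ is at most eight times uniform. So each $A_i$ is $(q,O(1/R'))$-stable. Since $R'\gg N^{1/(4K)}$, Theorem 3 follows.

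**In case (F),** each $A_i$ is invariant under diagonal translation by $H$. Choose a coset $y^0+H^3$ on which the average in (10) has modulus at least $\delta^{O(1)}$. Restrict $A_i$, as a function of two variables, to the corresponding coset of $H^2$. Extend it invariantly to the diagonal translates of that coset, and by zero elsewhere.

The new product is supported on the diagonal translates of $y^0+H^3$, which have total density $|G/H|^{-2}$. Its correlation with $F\chi$ is therefore at least $p^{-2K}\delta^{O(1)}$. Its factors are functions of $x_2-x_1$, $x_3-x_2$ and $x_3-x_1$. Together with the formula for $\chi$, this proves Theorem 2. ∎

## 4. A relative inverse theorem

We need Theorem 3 inside sparse pseudorandom sets, with a correlation that does not depend on their density.

Let $N$ be prime and $\Lambda\ge2$. A *weight* on $\mathbb Z_N^k$ is a product $W(x)=\prod_j\nu_j(\psi_j(x))$, where the $\psi_j$ are nonzero, pairwise non-proportional linear forms and
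$$0\le\nu_j\le\Lambda,\qquad\|\nu_j-1\|_{U^s(\mathbb Z_N)}\le\varepsilon.$$
Here $U^s$ is the usual Gowers norm. The number of factors in every weight below is at most an absolute constant, and we fix $s$ larger than that constant. Write $\mathcal E$ for any quantity of size $O(\Lambda^{O(1)}\varepsilon^c)$, with $c>0$ absolute.

The generalised von Neumann inequality (see [7]) states that $|\mathbb E\prod_jg_j(\psi_j(x))|\le\min_j\|g_j\|_{U^s}$ for bounded $g_j$ and at most $s$ such forms. Hence every weight has mean $1+\mathcal E$.

To *duplicate* a variable $z$, introduce a copy $z'$ and multiply the weight by the $z'$-copy of each factor involving $z$. The result is again a weight. In particular, if every factor of $W(x,z)$ involves $z$, expanding the square gives
$$\mathbb E_x|\mathbb E_zW(x,z)-1|^2=\mathcal E.\tag{11}$$

Let $w^\flat$ denote the point of the closed unit disc nearest to $w$. For $W$ as in (11) and bounded $g$, it follows that $K=\mathbb E_zWg$ satisfies $\|K-K^\flat\|_2=\mathcal E$. All our functions have sup norm $\Lambda^{O(1)}$. So we may interchange $K$ and $K^\flat$ in the averages below, at a cost of $\mathcal E$.

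Let $x=(x_1,\dots,x_k)$ with $k\in\{2,3\}$, and let $y$ be a possibly empty tuple of parameters. For a weight $W(x,y)$, let $W^\square$ be obtained by duplicating each $x_i$ in turn. Define
$$\|F\|_W^{2^k}=\mathbb E_{x,x',y}\,W^\square\prod_{I\subseteq[k]}\mathcal C^{|I|}F((x,x')_I,y).$$
This is nonnegative, being a weighted average of squared moduli.

**Lemma 9.** Let $W(x,y)W'(x,y,z)$ be a weight in which every factor of $W'$ involves $z$. Let $F(x,y)$ and $b_i(x,y,z)$ be bounded, with $b_i$ independent of $x_i$. Then
$$|\mathbb E\,WW'Fb_1\cdots b_k|\le\|F\|_W+\mathcal E.$$

*Proof.* Apply Cauchy–Schwarz $k$ times. At step $i$, let $V$ be the product of the current weight factors not involving $x_i$, and let $b$ be the product of the current copies of $b_i$. Writing $Y$ for the product of all other factors, use
$$|\mathbb E\,Vb\,\mathbb E_{x_i}Y|^2\le(1+\mathcal E)\,\mathbb E\,V|\mathbb E_{x_i}Y|^2.$$
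This removes $b_i$ and duplicates $x_i$. At the end, $z$ occurs only in the copies of $W'$, which (11) removes. ∎

**Lemma 10.** Let $k=2$ and let $F(x_1,x_2,y)$ be bounded. There are bounded $g_1(x_1,y)$ and $g_2(x_2,y)$ with
$$|\mathbb E\,WFg_1g_2|\ge\|F\|_W^{16}-\mathcal E.$$

*Proof.* We suppress $y$. Write $W=W_0W_1(x_1,x_2)W_2(x_2)$, where $W_1$ collects the factors involving $x_1$, and $W_2$ the other factors involving $x_2$. Put $V=W_0W_2(x_2)W_2(x_2')$ and
$$K(x_2,x_2')=\mathbb E_{x_1}\widetilde W_1\,F(x_1,x_2)\overline{F(x_1,x_2')},$$
where $\widetilde W_1$ is $W_1$ with $x_2$ duplicated. Then
$$\|F\|_W^4=\mathbb E\,V|K|^2=\mathbb E\,VK^\flat\overline K+\mathcal E.$$
Expand $\overline K$ and apply Lemma 9 with $z=x_1$. This gives $\|K^\flat\|_V\ge\|F\|_W^4-\mathcal E$.

No factor of $V$ involves both $x_2$ and $x_2'$. In the average defining $\|K^\flat\|_V^4$, choose for each $y$ the best values of the two duplicate variables. Their weights average to $1$ by (11). We obtain bounded $g_2(x_2,y)$ and $g'(x_2',y)$ with
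$$|\mathbb E\,VK^\flat g_2g'|\ge\|F\|_W^{16}-\mathcal E.$$

Replace $K^\flat$ by $K$ and expand. The average becomes $\mathbb E\,WFg_2g$, where $g(x_1,y)$ is the average over $x_2'$ of $\overline{F(x_1,x_2')}g'(x_2')$ times the weight factors involving $x_2'$. Take $g_1=g^\flat$. ∎

Call a weight on $\mathbb Z_N^3$ *invariant* if all its forms vanish at $(1,1,1)$.

**Theorem 11.** Let $W$ be an invariant weight with at most six factors. Let $F$ be bounded and invariant on $\mathbb Z_N^3$, with $\|F\|_W\ge\delta$. Put $\rho=\exp(-\delta^{-C})$, and suppose that
$$\varepsilon\le(\delta/\Lambda)^C,\qquad\log N\ge\rho^{-2}\log\Lambda.$$
Then there are $1\le q\le\sqrt N$ and a cylinder product $a$ with $(q,N^{-\rho})$-stable factors such that $|\mathbb E\,WFa|\ge\delta^C$.

*Proof.* Call the variables $u,v,w$. Let $W_0(u,w)$ be the product of the factors of $W$ not involving $v$. By invariance, each of them involves both $u$ and $w$. Put
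$$W^*(u,u',w)=W_0(u,w)W_0(u',w).$$
We show that the conclusion for $W^*$ implies the conclusion for $W$, with a larger $C$. Every factor of $W^*$ involves $w$. So a second application, with $w$ in the role of $v$, reduces to the weight $1$, which is Theorem 3. The hypothesis on $\varepsilon$ makes each $\mathcal E$ below negligible.

**From $F$ to $F^*$.** Let $\widetilde W=W^*W'$ be $W$ with $u$ duplicated. Apply Lemma 10 to $F(u,v,w)\overline{F(u',v,w)}$, with weight $\widetilde W$ and parameters $(u,u')$. This function has norm $\|F\|_W^2$. We get bounded $\alpha,\beta$ with
$$\big|\mathbb E\,\widetilde W\,F(u,v,w)\overline{F(u',v,w)}\,\alpha(u,u',v)\beta(u,u',w)\big|\ge\delta^{32}-\mathcal E.$$
We may take $\alpha,\beta$ invariant, by choosing them optimally for each pair $(0,u')$ and translating. Define the bounded invariant function
$$F^*(u,u',w)=\big(\mathbb E_vW'\,F(u,v,w)\overline{F(u',v,w)}\,\alpha(u,u',v)\big)^\flat.$$
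By Cauchy–Schwarz, $\mathbb E\,W^*|F^*|^2\ge\delta^{64}-\mathcal E$. Expand one copy of $F^*$ and apply Lemma 9 with $z=v$. This gives $\|F^*\|_{W^*}\ge\delta^{64}-\mathcal E$.

By the result for $W^*$, there are bounded $(q,\vartheta)$-stable functions $a(u,u')$, $b(u,w)$, $c(u',w)$ with $|\mathbb E\,W^*F^*abc|\ge\delta^{O(1)}$. Here $\vartheta=N^{-\rho'}$ and $\rho'=\exp(-\delta^{-O(1)})$.

**Back to $F$.** Expanding $F^*$ gives
$$\big|\mathbb E\,\widetilde W\cdot(Fb)(u,v,w)\cdot(\alpha a)(u,u',v)\cdot(\overline Fc)(u',v,w)\big|\ge\delta^{O(1)}.$$
Apply Lemma 9 with $x=(u,w)$, $y=v$, $z=u'$, and then apply Lemma 10. We get bounded $g_1(u,v)$ and $g_2(v,w)$ with
$$|\mathbb E\,WFb\,g_1g_2|\ge\delta^{O(1)}.\tag{12}$$

It remains to make $g_1,g_2$ stable. Put $R=\lceil\vartheta^{-1/2}\rceil$ and $j(mq)=R-(m\bmod R)$ for $0\le m<N$. For random $o\in\mathbb Z_N$, replace $g_i(x)$ by $g_i(x+j(v-o)q)$, where $x=(u,v,w)$. The new functions depend on the same pairs of variables and are $(q,O(1/R))$-stable.

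The variable $j(v-o)$ is independent of $x$, the function $WF$ is invariant, and $b$ is $(q,\vartheta)$-stable. So the mean over $o$ of the new average differs from the average in (12) by $O(\Lambda^{O(1)}R\vartheta)$. This is negligible by the hypothesis on $N$. Fix a suitable $o$. ∎

## 5. Proof of Theorem 1

Call a set *free* if it contains no configuration as in Theorem 1. We may assume that the coordinates of the differences $p_i-p_0$ have greatest common divisor $1$. If it is $g$, pass to the most popular residue class of $E$ modulo $g$ and rescale.

Let $\ell_1,\dots,\ell_r$, with $r\le6$, be pairwise non-proportional primitive integer linear forms whose kernels are the directions $p_i-p_j$.

- A *grid* of side $n$ is a set $z+q[n]^2$, with $q$ a positive integer.
- A *web* is a set $S=\{z\in\mathbb Z^2:\ell_j(z)\in A_j\text{ for all }j\}$, together with its defining sets $A_j\subseteq\mathbb Z$.

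Rescaling a grid to $[n]^2$ preserves webs and freeness. Intersections of webs are webs.

For $Q=[n]^2$, let $I_j$ be the smallest interval of integers containing $\ell_j(Q)$, and put $\alpha_j=\mathbb E_{z\in Q}1_{A_j}(\ell_j(z))$. Say that $S$ is *$\varepsilon$-uniform on $Q$* if
$$\|(1_{A_j}-\alpha_j)1_{I_j}\|_{U^s(\mathbb Z)}\le\varepsilon\|1_{I_j}\|_{U^s(\mathbb Z)}\qquad\text{for all }j.$$
Here $s$ is as in §4, and the Gowers norm on $\mathbb Z$ is defined with sums. Uniformity on other grids is defined by rescaling.

We use Gowers's local inverse theorem [5], in the form stated in [16, §2].

> There are $c_s,C_s>0$ with the following property. If $g:[n]\to[-1,1]$ and $\|g\|_{U^s(\mathbb Z)}\ge\varepsilon\|1_{[n]}\|_{U^s(\mathbb Z)}$, then, with $\gamma=c_s\varepsilon^{C_s}$, the interval $[n]$ can be partitioned into arithmetic progressions $P$ of average length at least $\gamma n^\gamma$ such that $\sum_P|\sum_{t\in P}g(t)|\ge\gamma n$.

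### 5.1 Making a web uniform

**Lemma 12.** Let $S$ be a web and $0<\varepsilon\le1/2$. Let $Q$ be a grid of side $n$, with $\log\log n\ge2\varepsilon^{-C}$. Then all but $\varepsilon|Q|$ points of $Q$ can be partitioned into grids on which $S$ is $\varepsilon$-uniform, and whose sides $n'$ satisfy
$$\log\log n'\ge\log\log n-\varepsilon^{-C}.$$

*Proof.* We first describe one refinement. Suppose uniformity fails on $Q=[n]^2$ for the index $j$. Put $\ell=\ell_j$ and $g=1_{A_j}-\alpha_j$.

For some $\gamma=\varepsilon^{O(1)}$, Gowers's theorem partitions $I_j$ into at most $n^{1-\gamma}$ progressions with $\sum_P|\sum_Pg|\ge\gamma n$. Intersect them with intervals of length at most $n^{1-\gamma/2}$. We get $O(n^{1-\gamma/2})$ progressions of diameter at most $n^{1-\gamma/2}$, satisfying the same inequality.

Let $m(t)=|Q\cap\ell^{-1}(t)|$. Up to $O(1)$, this is a constant multiple of the length of the chord $\ell=t$ of the square $[1,n]^2$. Thus on $I_j$ we have $|m(t)-m(t')|\ll|t-t'|+1$. Also $m(t)\gg\gamma n$ when $t$ is at least $\gamma n/8$ from the ends of $I_j$. The progressions that come closer to the ends contribute at most $\gamma n/2$ to the sum above. Therefore
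$$\sum_P\Big|\sum_{z\in Q\cap\ell^{-1}(P)}g(\ell(z))\Big|\gg\gamma^2n^2.\tag{13}$$

For each $P$, tile $\mathbb Z^2$ by grids of side $\lceil n^{\gamma/4}\rceil$ whose step is the common difference of $P$ (taken to be $1$ if $|P|=1$). Keep the tiles contained in $Q\cap\ell^{-1}(P)$.

A point $z\in Q$ is missed only if it is within $O(n^{1-\gamma/4})$ of the boundary of $Q$, or if $\ell(z)$ is within $O(n^{\gamma/4})$ terms of an end of its progression. There are $O(n^{2-\gamma/4})$ such points. Make each of them a singleton cell. By (13), the conditional expectation of $1_{A_j}\circ\ell_j$ on the resulting partition has variance $\gg\gamma^4$.

Now iterate, never refining the singletons. As long as the non-uniform grids cover at least $\varepsilon|Q|/2$ points, refine all of them. The energy
$$\sum_j\|\mathbb E(1_{A_j}\circ\ell_j\mid\text{partition})\|_2^2$$
is at most $6$ and increases by $\gg\varepsilon\gamma^4$ in each round. So there are $\varepsilon^{-O(1)}$ rounds. Each lowers the $\log\log$ of a side by at most $\log(4/\gamma)$. For large $C$, all sides remain large enough for the argument above, and the singletons number at most $\varepsilon|Q|/2$. ∎

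### 5.2 The density increment

**Lemma 13.** Let $0<\sigma\le1/2$, $\kappa=\delta^C$ and $\rho=\exp(-\delta^{-C})$. Suppose that $\varepsilon\le(\delta\sigma)^C$ and $\log n\ge\rho^{-2}\log(1/\sigma)$.

Let $S$ be a web that is $\varepsilon$-uniform on $Q=[n]^2$, with $|S\cap Q|\ge\sigma n^2$. Let $E\subseteq S\cap Q$ be free, with $|E|=\delta'|S\cap Q|$ and $\delta'\ge\delta$. Then there are a grid $Q'\subseteq Q$ of side at least $n^\rho$ and a web $S'$ such that
$$|E\cap S'\cap Q'|\ge(\delta'+\kappa)|S'\cap Q'|+\kappa\sigma|Q'|.\tag{14}$$

*Proof.* Choose a prime $N\in[C_0n,2C_0n]$, with $C_0$ large in terms of the pattern, and embed $Q$ in $\mathbb Z_N^2$. Define $\nu_j=1_{A_j}/\alpha_j$ on $I_j$, and $\nu_j=1$ elsewhere in $\mathbb Z_N$. Since $\alpha_j\ge\sigma$, §4 applies with $\Lambda=1/\sigma$ and with $\varepsilon/\sigma$ in place of $\varepsilon$.

Put $\alpha=\prod_j\alpha_j$ and $W_0(z)=\prod_j\nu_j(\ell_j(z))$. On $Q$ we have $W_0=1_S/\alpha$. Let $\mathcal W(z,d)$ be the product of the factors $\nu_j(\ell_j(z+dp_i))$, with each distinct linear form taken once. Both $W_0$ and $\mathcal W$ are weights. Define
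$$\mathcal T(f_0,\dots,f_3)=\mathbb E_{z,d}\,\mathcal W(z,d)\prod_if_i(z+dp_i).$$

**Step 1: counting.** For any weight $W$, expanding $\|W-1\|_{U^2}^4$ gives an alternating sum of means of weights. So every Fourier coefficient of $W-1$ is $\mathcal E$.

Convolving $1_Q$ with the uniform measure on a box of side $\lceil\tau N\rceil$ changes it by $O(\tau)$ in $L^1$. The result is bounded and has Fourier $\ell^1$ norm at most $1/\tau$. Taking $\tau$ to be a small power of $\varepsilon$, we obtain
$$\mathbb E\,W_01_Q=n^2/N^2+\mathcal E,\qquad\mathcal T(1_Q,\dots,1_Q)=\mathbb E_{z,d}\prod_i1_Q(z+dp_i)+\mathcal E\gg1.$$
The first estimate gives $|S\cap Q|\le2\alpha n^2$, and hence $\alpha\ge\sigma/2$. The second is unchanged if $1_Q$ is replaced by $1_{S\cap Q}$ in $\mathcal T$, because $\mathcal W$ vanishes when some $z+dp_i\in Q\setminus S$.

By the assumption on the greatest common divisor, a configuration in $Q$ modulo $N$ has $d$ congruent to an integer of size $O(n)$. For large $C_0$, it is therefore a configuration in $\mathbb Z^2$. Since $E$ is free, only $d=0$ contributes to $\mathcal T(1_E,\dots,1_E)$, which is thus at most $\Lambda^{O(1)}/N$.

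Put $f=1_E-\delta'1_{S\cap Q}$. By telescoping, $|\mathcal T(f_0,\dots,f_3)|\gg\delta^4$ for some bounded $f_i$, one of which is $f$. Relabel and translate the pattern so that $f_0=f$ and $p_0=0$.

**Step 2: the inverse theorem.** No three points of the pattern are collinear. So there are nonzero integers $c_i$ such that the vectors $w_i=c_ip_i$ satisfy $w_1+w_2+w_3=0$, and $w_1,w_2$ are independent. Make the surjective linear substitution
$$z=\pi(x):=\sum_{i=1}^3x_iw_i,\qquad d=t-\sum_{i=1}^3c_ix_i.$$
Then $z+dp_i$ is independent of $x_i$. The factors of $\mathcal W$ not involving $t$ form the invariant weight $W=W_0\circ\pi$. Lemma 9 gives $\|f\circ\pi\|_W\gg\delta^4$.

Apply Theorem 11, and recall that $W_0f=f/\alpha$. We get $q\le\sqrt N$ and a cylinder product with $(q,\vartheta)$-stable factors $a_i$ such that
$$|\mathbb E_xf(\pi(x))\,a_1(x)a_2(x)a_3(x)|\ge\kappa_1\alpha.\tag{15}$$
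Here $\kappa_1=\delta^{O(1)}$, $\vartheta=N^{-\rho_1}$ and $\rho_1=\exp(-\delta^{-O(1)})$.

**Step 3: passing to grids.** Let $D=|\det(w_1,w_2)|$ and $M=\lfloor\vartheta^{-1/4}\rfloor$. For $m\in\mathbb Z^2$, define $\iota(m)=(\iota_1,\iota_2,0)\in\mathbb Z^3$ by $Dm=\iota_1w_1+\iota_2w_2$. In (15), replace $x$ by $x+q\iota(m)$ and average over $m\in[M]^2$.

By stability, $a_i(x+q\iota(m))$ is unchanged if we subtract $q\iota_{i+1}(m)$ from every coordinate, except with probability $O(M\vartheta)$. After this subtraction it depends on $m$ only through $\iota_{i+2}(m)-\iota_{i+1}(m)$. This form vanishes at $w_i$, so it is a multiple of one of the $\ell_j$. Hence
$$\mathbb E_x\Big|\mathbb E_{m\in[M]^2}f(\pi(x)+qDm)\prod_{i=1}^3a_{i,x}(m)\Big|\ge\kappa_1\alpha/2,$$
where each $a_{i,x}$ is a bounded function of one $\ell_j(m)$.

Split each $a_{i,x}$ into the positive and negative parts of its real and imaginary parts, and then into level sets. At the cost of a factor $64$, we may assume that the $a_{i,x}$ are indicators. For each $x$, these three sets and their complements partition $[M]^2$ into eight pieces $Y$, each cut out by a web. Put
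$$f_{x,Y}=\mathbb E_mf(\pi(x)+qDm)1_Y(m),\qquad s_{x,Y}=\mathbb E_m1_{S\cap Q}(\pi(x)+qDm)1_Y(m).$$
Then $\mathbb E_x\sum_Y|f_{x,Y}|\gg\kappa_1\alpha$, while $\mathbb E_x\sum_Yf_{x,Y}=\mathbb Ef=0$. So
$$\mathbb E_x\sum_Y\max(f_{x,Y},0)\gg\kappa_1\alpha.$$

The sets $Q_x=\pi(x)+qD[M]^2$ have diameter $O(N^{3/4})$. Those not contained in $Q$ contribute $O(N^{-1/4})$ to the last average, which is negligible. Also $\mathbb E_x\sum_Y(s_{x,Y}+\alpha)\le10\alpha$. Thus for some $x$ with $Q_x\subseteq Q$ and some $Y$,
$$f_{x,Y}\gg\kappa_1(s_{x,Y}+\alpha).$$
Take $Q'=Q_x$, and let $S'$ be the intersection of $S$ with the web corresponding to $Y$. Since $\alpha\ge\sigma/2$, this gives (14). ∎

### 5.3 The iteration

Let $E\subseteq[n]^2$ be free and nonempty, and put $\delta=\min(|E|/n^2,1/2)$. With $C$ and $\kappa$ as in Lemma 13, set
$$k_*=\lceil1/\kappa\rceil,\qquad\sigma_k=\tfrac12(\kappa/2)^k,\qquad\varepsilon=(\delta\sigma_{k_*})^C.$$
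Then $\varepsilon^{-1}\le\exp(\delta^{-O(1)})$.

We construct grids $Q_k$ and webs $S_k$ such that

- $S_k$ is $\varepsilon$-uniform on $Q_k$,
- $|S_k\cap Q_k|\ge\sigma_k|Q_k|$, and
- $E$ has density $\delta_k\ge\delta+k\kappa$ in $S_k\cap Q_k$.

Start with $Q_0=[n]^2$ and $S_0=\mathbb Z^2$.

Given stage $k<k_*$, Lemma 13 provides a grid $Q'$ and a web $S'$ such that the function
$$1_{E\cap S'}-(\delta_k+\kappa)1_{S'}$$
has mean at least $\kappa\sigma_k=2\sigma_{k+1}$ on $Q'$. Apply Lemma 12 to $S'$ and $Q'$. The function is at most $1$, and $\varepsilon\le\sigma_{k+1}$. So it has mean at least $\sigma_{k+1}$ on one of the resulting grids. Take this grid as $Q_{k+1}$, and put $S_{k+1}=S'$. All three properties hold.

Each step lowers the $\log\log$ of the side by at most $\exp(\delta^{-O(1)})$. Both lemmas apply as long as this $\log\log$ exceeds a threshold of size $\exp(\delta^{-O(1)})$. We cannot complete $k_*$ steps, since the density would then exceed $1$. Therefore
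$$\log\log n\le\exp(\delta^{-O(1)}),$$
which proves Theorem 1. ∎
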